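\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[letterpaper,textwidth=6in,textheight=8.5in,centering]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}

\title[Failure of the inviscid limit with zero heat conductivity]
{Failure of the inviscid limit for the one-dimensional compressible Navier-Stokes equations with zero heat conductivity}
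\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the vanishing viscosity limit can fail for one-dimensional gas dynamics without heat conduction, for Riemann data and away from vacuum. Given a thermally perfect gas and a sufficiently strong shock, we construct a positive analytic viscosity law $\mu(\theta)$ and uniformly bounded solutions whose initial values converge strongly, but whose density and temperature oscillate throughout the region swept by the shock. If the specific heat varies with the temperature, as in a vibrating diatomic gas, the weak limit does not solve the Euler equations. The cause is the failure of the Shizuta-Kawashima condition: the shock layer pulsates, and the undamped entropy mode keeps a permanent record of the pulsation. The proof rests on a singular limit in which the Evans function becomes explicit, a Hopf bifurcation with a nondecaying wake, and a shadowing argument that removes the wake from the initial values. Our viscosity is not monotone in the temperature; the case of constant viscosity is not decided here.
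\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In one space dimension and in Lagrangian coordinates, a viscous gas which does not conduct heat is governed by
\begin{equation}\label{NS}
\begin{cases}
v_t-u_x=0,\\[1mm]
u_t+p_x=\nu\left(\mu(\theta)\frac{u_x}{v}\right)_x,\\[1mm]
E_t+(pu)_x=\nu\left(\mu(\theta)\frac{uu_x}{v}\right)_x.
\end{cases}
\end{equation}
The unknown $U=(v,u,\theta)$ consists of the specific volume, the velocity and the temperature, and $E=e+\frac12u^2$. The viscosity coefficient is $\nu\mu(\theta)$, where $\mu>0$ and $\nu>0$ is a small parameter. The gas is thermally perfect,
\[
p=\frac{R\theta}{v},\qquad e=e(\theta),\qquad \theta\,ds=de+p\,dv,
\]
and we assume throughout that
\begin{equation}\label{G}
e\text{ is real-analytic on }(0,\infty),\qquad \inf e'>0,\qquad \partial_v^2p(v,s)>0.
\end{equation}
This covers the polytropic gas, for which $e'$ is constant. It also covers a diatomic gas with vibrational energy in equilibrium,
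\begin{equation}\label{vib}
e=\frac52R\theta+\frac{R\theta_v}{\exp(\theta_v/\theta)-1},\qquad \theta_v>0.
\end{equation}
Indeed, for $R=1$ the last condition in \eqref{G} reads $(1+\theta_e)(2+\theta_e)+\theta\theta_{ee}>0$, and \eqref{vib} satisfies $e'\ge\frac52$ and $0<\theta e''\le3$. Vibrational relaxation is a physical origin of system \eqref{NS}; see \cite{Liu,VK}.

Any state with constant $p$ and $u$ and an arbitrary entropy $s(x)$ is a stationary solution of \eqref{NS}. Thus the entropy mode is undamped, and the Shizuta-Kawashima condition \cite{ShK} fails. Following Liu \cite{Liu}, Guo-Li-Wu-Xu \cite{GLWX} ask to what extent nonlinear stability survives this failure. The published answers for \eqref{NS} are positive. Liu-Zeng \cite{LZ} treated constant states and Hu-Yin \cite{HY} treated rarefaction waves. In \cite{GLWX} the superposition of a weak rarefaction and a weak viscous shock is shown to be stable; the heat-conducting case is due to Kang-Vasseur-Wang \cite{KVW}.

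Since $\nu$ can be scaled out, large-time behavior is tied to the limit $\nu\to0$, in which one expects the Euler equations. This is known for isentropic flow with large data \cite{DiP,CP}, for small BV data with artificial viscosity \cite{BB}, and for small BV solutions of the barotropic Euler equations with physical viscosity \cite{KV,CKV}. It is also known for flows with weak or spectrally stable shocks \cite{HL,GX,GMWZ}, and for a special class of thermoelastic media \cite{CD}. For full gas dynamics with large data there is no compactness theorem. Serre \cite{Serre} and E \cite{E} showed that oscillations present in the initial values propagate. This leaves open whether the flow can \emph{create} oscillations which survive the inviscid limit.

A possible source of oscillations is an unstable shock layer. Texier-Zumbrun \cite{TZ} and Sandstede-Scheel \cite{SS} proved that a pair of eigenvalues crossing the imaginary axis produces time-periodic viscous shocks. In these works the crossing is a hypothesis, and all modes are damped. The periodic shocks then tend exponentially to constant states and leave no trace as $\nu\to0$. Barker-Freist\"uhler-Zumbrun \cite{BFZ} observed such a crossing numerically in an artificial system, but not in gas dynamics. For ideal gases with constant transport coefficients, the computations of \cite{HLZ} and the recent theorem of Humpherys \cite{H} point to stability. Oscillations downstream of a shock are known to destroy BV bounds for the Godunov scheme \cite{BBJ}.

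In this paper we prove that a shock of \eqref{NS} can pulsate and leave a permanent wake, and that the inviscid limit then fails. To our knowledge, this is the first example in which bounded solutions of the one-dimensional Navier-Stokes equations, with strongly convergent data and no vacuum, have a limit that does not solve the Euler equations.

\subsection{Riemann problem for the inviscid system}
The Euler system is \eqref{NS} with $\nu=0$. Its characteristic speeds are $-c,0,c$, where $c^2=-\partial_vp(v,s)$. Fix a right state $U_r$. For large $\sigma$, the Rankine-Hugoniot conditions
\begin{equation}\label{RH}
u_l-u_r=\sigma(v_r-v_l),\qquad p_l-p_r=\sigma(u_l-u_r),\qquad \sigma(E_l-E_r)=p_lu_l-p_ru_r
\end{equation}
give a 3-shock $(U_l,U_r)$ with $c_r<\sigma<c_l$; see Lemma \ref{lem:shock}. This shock has a monotone viscous profile for every positive $\mu$. The solutions constructed below stay close to that profile on the viscous scale, but behave differently in the limit.

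\subsection{The main results}

\begin{theorem}[Failure of the inviscid limit]\label{thm:main}
Assume \eqref{G} and fix $U_r$. There is $\sigma_0$ with the following property. Let $\sigma\ge\sigma_0$, and let $\mu_0(\theta)$ be any positive real-analytic function. Then there are a viscosity law
\begin{equation}\label{law}
\mu(\theta)=\mu_0(\theta)+\frac{C_0h^2}{\big(h^2+(e(\theta)-e_0)^2\big)^2},\qquad C_0,h>0,
\end{equation}
a state $U_L$, a nonconstant periodic function $\theta_\infty$, times $T_\nu\to\infty$ and, for all small $\nu$, strong solutions $U^\nu$ of \eqref{NS} on $[0,T_\nu]\times\R$ such that the following statements hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(Bounds and initial values.)} The functions $U^\nu$ take values in a fixed compact subset of $\R_+\times\R\times\R_+$, and
\[
\|U^\nu(0,\cdot)-U_L\|_{L^2(\R_-)}+\|U^\nu(0,\cdot)-U_r\|_{L^2(\R_+)}\to0\qquad\text{as }\nu\to0.
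\]
\item \textup{(Oscillations.)} Put $U_\infty=(R\theta_\infty/p_L,u_L,\theta_\infty)$. Locally uniformly in each of three open sectors of $\{t>0\}$,
\[
U^\nu\to U_L\ \ (x<0),\qquad U^\nu-U_\infty(x/\nu)\to0\ \ (0<x<\sigma t),\qquad U^\nu\to U_r\ \ (x>\sigma t).
\]
In particular, no subsequence converges almost everywhere on an open subset of the middle sector.
\item \textup{(Wrong limit.)} If $e''(\theta_l)\ne0$, the weak limit of $(v^\nu,u^\nu,E^\nu)$ is not a weak solution of the Euler system. This is always the case for the gas \eqref{vib}.
\item \textup{(Polytropic gas.)} If $e'$ is constant, then $U_L=U_l$ and the weak limit is the shock \eqref{RH}. However, in the middle sector the weak limit of $s^\nu$ is strictly smaller than $s_l$.
\end{enumerate}
The numbers $h$ and $|U_L-U_l|$ can be taken arbitrarily small, with $C_0$ fixed.
\end{theorem}

The oscillations are produced by the following exact solution.

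\begin{theorem}[Pulsating shock with a permanent wake]\label{thm:puls}
With $\mu$ and $U_\infty$ as in Theorem \ref{thm:main} and $\nu=1$, system \eqref{NS} has a classical solution $U^\sharp$ on $\R^2$ such that, for some $T_*,a>0$,
\begin{gather*}
U^\sharp(t+T_*,x+\sigma T_*)=U^\sharp(t,x),\\
U^\sharp-U_r=O(e^{-a|x-\sigma t|})\ \ (x\ge\sigma t),\qquad U^\sharp-U_\infty(x)=O(e^{-a|x-\sigma t|})\ \ (x\le\sigma t).
\end{gather*}
The same bounds hold for the first derivatives of these differences.
\end{theorem}

\begin{corollary}[The piston problem]\label{cor}
The functions $U^\sharp(t/\nu,x/\nu)$ solve \eqref{NS} for all $t>0$, $x>0$. Their initial values and their piston velocities $u(t,0)$ have uniformly bounded variation, and differ from $U_r$ and $u_L$ by $O(e^{-ax/\nu})$ and $O(e^{-a\sigma t/\nu})$. Conclusions \textup{(ii)-(iv)} hold in $x>0$. If $e''(\theta_l)\neq0$, no Euler shock with right state $U_r$ and left velocity $u_L$ has speed $\sigma$.
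\end{corollary}

\begin{remark}
Uniform bounds, absence of vacuum, genuine nonlinearity and the second law therefore do not imply compactness for viscous gas dynamics, nor do they identify the limit. Any general convergence theorem must use heat conduction, smallness, or further properties of $\mu$.
\end{remark}

\begin{remark}
The viscosity \eqref{law} is designed for the given shock. For small $h$ it is close to the prescribed law $\mu_0$ outside a thin temperature window, where it has a tall peak. We make no claim of failure for constant or monotone $\mu$. The initial values in Theorem \ref{thm:main} depend on $\nu$ and oscillate on an interval whose length tends to zero, at a rate we do not quantify. Corollary \ref{cor} shows that the oscillations are created by the shock and are not inherited from the data.
\end{remark}

\subsection{Main difficulties and key ideas of the proof}\

\smallskip
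\noindent\textbf{(i) An explicit Evans function.}
We must locate an imaginary eigenvalue of a large shock. Measuring perturbations relative to the level sets of the temperature removes the derivative of $\mu$ from the eigenvalue problem. The viscosity then enters only through the measure $d\xi$ along the profile, and we let this measure concentrate at one temperature. The layer becomes a rigid slab between two thin fronts. Density perturbations cross the slab with a delay, while the stress returns instantly. The Evans function converges to $A_0+A_1\zeta+(B_0+B_1\zeta)e^{-\zeta}$, and for strong shocks its roots cross the imaginary axis.

\smallskip
\noindent\textbf{(ii) Bifurcation with an undamped mode.}
The entropy mode has a purely imaginary spatial exponent at every frequency, so the periodic solutions are not localized. Taking the effective viscous flux, which is also central in \cite{GLWX}, as an unknown makes the system semilinear. The wake then enters only as a coefficient of the viscous stress, which decays. Apart from this, the argument follows the scheme of \cite{CR,SS}.

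\smallskip
\noindent\textbf{(iii) Removing the initial wake.}
The wake of $U^\sharp$ extends to $x=-\infty$. Cutting it off at distance $L$ causes an error $e^{-aL}$, which must be controlled for times much longer than $L$. We do not know whether $U^\sharp$ is stable. We show instead that only finitely many modes grow faster than any given exponential rate, and we remove them by the choice of the initial values. The energy estimate uses a weight in the manner of Goodman \cite{Good}. As in \cite{GLWX}, it exploits the motion of the shock across the entropy characteristics.

\smallskip
Section 2 contains the profile and its Evans function. In Section 3 we state three propositions and deduce the main results. Sections 4, 5 and 6 prove the propositions and correspond to (i), (ii) and (iii).

\smallskip
\noindent$\bullet$ \textbf{Notation.} We write $f\lesssim g$ for $f\le Cg$, and $\av f$ for the mean of a periodic function. The function $\chi$ is a smooth monotone step with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. A strong solution differs from a smooth background by an element of $C([0,T];H^1)$ and has $u_{xx}\in L^2_{\rm loc}$.

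\section{Preliminaries}

\subsection{Normalization and equivalent systems}
Replace $(t,v,u,p,e,R\theta)$ by
\[
\Big(\sigma t,\ \frac v{v_r},\ \frac{u-u_r}{\sigma v_r},\ \frac p{\sigma^2v_r},\ \frac e{\sigma^2v_r^2},\ \frac{R\theta}{\sigma^2v_r^2}\Big).
\]
This preserves \eqref{NS} and \eqref{G}, up to a constant factor in $\mu$, and gives
\[
R=\sigma=v_r=1,\qquad u_r=0,\qquad p_r=\theta_r=:\delta .
\]
Note that $\delta\to0$ as the original $\sigma$ tends to infinity. We regard $\theta$ and $\mu$ as functions of $e$. Then $0<\theta_e\le\Lambda_0$, with $\Lambda_0$ independent of $\delta$. A dilation of $(t,x)$ changes $\nu\mu$ by an arbitrary constant factor. We may therefore take $\nu=1$ and
\begin{equation}\label{mu}
\mu=k\mu_h,\qquad \mu_h(e)=h\mu_0(e)+\frac2\pi\,\frac{h^3}{(h^2+(e-e_0)^2)^2},\qquad k>0 .
\end{equation}
The last term has integral one and concentrates at $e_0$ as $h\to0$.

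With $P=p-\mu u_x/v$, system \eqref{NS} becomes
\begin{equation}\label{sysv}
v_t=u_x,\qquad u_t+P_x=0,\qquad e_t+Pu_x=0,\qquad \mu u_x=\theta-Pv.
\end{equation}
In the unknowns $(u,P,p,e)$, with $v=\theta(e)/p$, it is semilinear:
\begin{equation}\label{sysP}
\begin{aligned}
&u_t+P_x=0,&&u_x+\frac v\mu(P-p)=0,\\
&p_t-\frac{p+\theta_eP}{\mu}(P-p)=0,\qquad&&e_t-\frac{Pv}\mu(P-p)=0.
\end{aligned}
\end{equation}
In the unknowns $V=(u,p,s)$, it reads
\begin{equation}\label{syss}
u_t+p_x=(mu_x)_x,\qquad p_t+c^2u_x=\frac{\theta_em}{v}u_x^2,\qquad s_t=\frac m\theta u_x^2,
\end{equation}
where $m=\mu/v$ and $c^2=(1+\theta_e)p/v$.

\subsection{Viscous shock waves}
Let $\xi=x-t$ and $\Delta=1-v$. A traveling wave of \eqref{sysv} with speed one and right state $U_r$ satisfies
\begin{equation}\label{prof}
u=\Delta,\qquad P=\delta+\Delta,\qquad e=e_r+\delta\Delta+\tfrac12\Delta^2,\qquad \mu v'=K(v):=Pv-\theta(e).
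\end{equation}
The zeros of $K$ correspond to the solutions of \eqref{RH}. A prime denotes $d/d\xi$, and a dot denotes $d/dv$ along the curve \eqref{prof}. Thus $\dot P=-1$, $\dot e=-P$ and $\dot K=(1+\theta_e)P-v$. At a zero of $K$ we have $\dot K=v(c^2-1)$.

\begin{lemma}\label{lem:shock}
For small $\delta$, we have $K=\Delta(1+O(\delta+\Delta))$. The function $K$ has a largest zero $v_l$ in $(0,1)$, the number $1-v_l$ is bounded below independently of $\delta$, and $c_r<1<c_l$.
\end{lemma}

\begin{proof}
The expansion follows from $\theta(e)=\delta+O(\delta\Delta+\Delta^2)$, with a constant depending only on $\Lambda_0$. Since $K(0)<0$, it gives the existence of $v_l$ and the lower bound. Also $c_r^2\le(1+\Lambda_0)\delta<1$.

The function $\Pi=K/v=P-p$ is positive on $(v_l,1)$, so $\dot\Pi(v_l)\ge0$. Suppose that $\dot\Pi(v_l)=0$. From $\theta\dot s=-\Pi$ we get $\dot s=\ddot s=0$ at $v_l$. Hence $\ddot\Pi(v_l)=-\partial_v^2p(v,s)<0$, which contradicts the positivity of $\Pi$. So $\dot K(v_l)>0$, that is, $c_l>1$.
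\end{proof}

Consequently \eqref{prof} has a solution with $v'>0$ that tends exponentially to $U_l$ and $U_r$. We fix its translate by $v(0)=(1+v_l)/2$.

\subsection{The eigenvalue problem}
Consider perturbations $e^{zt}(\phi,\psi,Q,\eps)(\xi)$ of $(v,u,P,e)$. The pressure perturbation is $\varpi=(\theta_e\eps-p\phi)/v$, and all coefficients are evaluated on the profile. Since $P>0$, the last equation in \eqref{sysv} may be replaced by $(\int\mu\,de)_t=P(Pv-\theta)$. With $D=z-\partial_\xi$, the linearized system is
\begin{equation}\label{lin}
\begin{gathered}
D\phi=\psi',\qquad D\psi+Q'=0,\qquad D\eps+P\psi'-v'Q=0,\\
D(\mu\eps)=(Pv+K)Q+P^2\phi-P\theta_e\eps.
\end{gathered}
\end{equation}
For $z\neq0$, put $j=\eps/P$ and
\[
\hat v=\phi+j,\qquad \hat u=\psi-j,\qquad \hat P=Q-j,\qquad \omega=-\frac{z\mu j}{K},
\]
so that $zj=-\omega v'$. The first three equations in \eqref{lin} become
\[
\hat u'+\hat v'=z\hat v+\omega v',\qquad \hat P'-\hat u'=-z\hat u+\omega v',\qquad \hat u'=(\omega+\hat P/P)v'.
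\]
In the fourth equation, $z\mu\eps=-PK\omega$, and the right side equals $(Pv+K)\hat P+P^2\hat v-j\frac{d}{dv}(PK)$. The terms containing $\frac d{dv}(PK)$ cancel. With $\alpha=v/K+1/P$ and $d\xi=\mu\,dv/K$, we obtain
\begin{equation}\label{red}
\begin{aligned}
d\omega&=z\Big(\omega+\alpha\hat P+\frac PK\hat v\Big)d\xi,\qquad& d\hat v&=z\hat v\,d\xi-\frac{\hat P}{P}\,dv,\\
d\hat u&=\Big(\omega+\frac{\hat P}P\Big)dv,& d\hat P&=-z\hat u\,d\xi+\Big(2\omega+\frac{\hat P}P\Big)dv.
\end{aligned}
\end{equation}
The vector $Y=(K\omega,\hat v,\hat u,\hat P)$ is related to $(\psi,Q,\varpi,\eps)$ by a matrix which is invertible up to both end states. It solves
\begin{equation}\label{fuchs}
K\dot Y=\big(M_0(v)+z\mu M_1(v)\big)Y,
\end{equation}
where $M_0$ and $M_1$ are analytic on $[v_l,1]$ and independent of $z$ and $\mu$. At both end points, $M_0$ has the eigenvalues $\dot K,0,0,0$.

At an end state, \eqref{lin} reduces to
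\begin{equation}\label{const}
m\psi'=\varpi-Q,\qquad Q'=\psi'-z\psi,\qquad \varpi'=z\varpi+c^2\psi',\qquad \eps'=z\eps+p\psi'.
\end{equation}
The spatial exponents of \eqref{const} are $\kappa=z$, with eigenvector $(0,0,0,1)$, and the three roots of
\begin{equation}\label{cubic}
\kappa^2\big(c^2+m(z-\kappa)\big)=(z-\kappa)^2.
\end{equation}

\begin{lemma}\label{lem:roots}
For $z\in i\R\setminus\{0\}$, equation \eqref{cubic} has one root with $\re\kappa<0$ and two with $\re\kappa>0$. For $|z|\ge1$, their real parts are bounded away from zero.
\end{lemma}

\begin{proof}
If $\kappa$ is imaginary, the imaginary part of \eqref{cubic} gives $\kappa(z-\kappa)=0$. The equation then forces $\kappa=z=0$. As $|z|\to\infty$, the roots are $\pm(z/m)^{1/2}(1+o(1))$ and $z+c^2/m+o(1)$. The lemma follows by continuity.
\end{proof}

We use the following form of the Frobenius theorem \cite[Chapter 4]{CL}. Suppose that $B(x)$ is analytic at $0$, that $B(0)Y_0=\rho Y_0$, and that none of $\rho+1,\rho+2,\dots$ is an eigenvalue of $B(0)$. Then $x\,dY/dx=BY$ has a unique solution of the form $x^\rho$ times an analytic function with value $Y_0$ at $0$. It depends analytically on any parameter on which $B$, $\rho$ and $Y_0$ do.

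The exponents of \eqref{fuchs} at the end points are $\rho=\mu\kappa/\dot K$. Let $z\in i\R\setminus\{0\}$. Denote by $Y^+$ the Frobenius solution at $v=1$ belonging to the root with $\re\kappa<0$. Denote by $Y^-$ the Frobenius solution of the adjoint system at $v_l$, written as a row, with exponent $-\rho$, where $\rho$ belongs to the root with $\re\kappa<0$ there. Both exist, because their exponents are the only ones with positive real part. The \emph{Evans function}
\[
\cE=Y^-Y^+
\]
does not depend on $v$. It is locally real-analytic in $(z,k,h,e_0)$, and is defined up to a nonvanishing analytic factor.

The solution $Y^+$ spans the solutions which decay as $\xi\to+\infty$. The row $Y^-$ decays as $\xi\to-\infty$. It annihilates exactly the three-dimensional space of solutions bounded at $-\infty$, and these satisfy
\begin{equation}\label{wake}
(\psi,Q,\varpi,\eps)=\mathcal Ae^{z\xi}(0,0,0,1)+\text{exponentially decaying terms}.
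\end{equation}
Hence $\cE=0$ if and only if $Y^+$ is bounded. In that case we call $\mathcal A$ its \emph{wake amplitude}. Also $Y^-$ is then bounded, since the adjoint solutions bounded at $+\infty$ form the annihilator of $Y^+$.

\section{Proof of the main results}

\subsection{An imaginary eigenvalue and a periodic shock}
We fix the time period to be $2\pi$, and use $\lambda=(k,e_0)$ in \eqref{mu} as parameters.

\begin{proposition}\label{prop:spec}
Let $\delta$ be small, depending only on $\Lambda_0$. For arbitrarily small values of $h$, there is $\lambda_*\in(0,\infty)\times(e_r,e_l)$ such that:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\cE(i;\lambda_*)=0$, and $\lambda\mapsto\cE(i;\lambda)\in\mathbb C\simeq\R^2$ has an invertible differential at $\lambda_*$;
\item $\cE(in;\lambda_*)\ne0$ for all integers $n\ge2$;
\item the wake amplitude $\mathcal A$ at $z=i$ is not zero.
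\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:hopf}
Fix $h$ and $\lambda_*$ as above. There is $a>0$ and, for each small $r>0$, there are $\lambda=\lambda_*+O(r)$ and a $C^4$ solution of \eqref{sysP}, $2\pi$-periodic in $t$ for fixed $\xi$, such that
\begin{align*}
(u,P,p,e)^\sharp-(0,\delta,\delta,e_r)&=O(e^{-a\xi}),&&\xi\ge0,\\
(u,P,p,e)^\sharp-(u_L,p_L,p_L,e_\infty(x))&=O(e^{a\xi}),&&\xi\le0.
\end{align*}
The same bounds hold for derivatives up to order four. Here $(u_L,p_L)=(u_l,p_l)+O(r)$ is constant, $e_\infty$ is $2\pi$-periodic, and
\begin{equation}\label{einf}
e_\infty(x)=e_l+r\re(\mathcal Ae^{ix})+O(r^2).
\end{equation}
\end{proposition}

\subsection{Truncation of the wake}
Fix a small $r$. Let $V^\sharp=(u,p,s)^\sharp$, and let $s_\infty(x)$ be the entropy of the state $(p_L,e_\infty(x))$. Define
\begin{equation}\label{VL}
V^L(t,x)=V^\sharp(t,x)+\chi(x+L)\big(0,0,s_l-s_\infty(x)\big),\qquad L\ge1.
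\end{equation}

\begin{proposition}\label{prop:trunc}
For every $T_0>0$ there is $L_0$ such that, for $L\ge L_0$, system \eqref{syss} has a strong solution $V$ on $[0,T_0L]\times\R$ with
\[
\sup_{0\le t\le T_0L}\|(V-V^L)(t)\|_{H^1(\R)}\le e^{-aL/5}.
\]
\end{proposition}

\subsection{The inviscid limit}
Put $\theta_\infty=\theta(e_\infty)$ and $v_\infty=\theta_\infty/p_L$, and let $U_L$ be the state with $(u,p,s)=(u_L,p_L,s_l)$. By \eqref{einf} and Proposition \ref{prop:spec}(c), $\theta_\infty$ is not constant. After undoing the normalization and dilating $(t,x)$, the viscosity has the form \eqref{law}. Thus Proposition \ref{prop:hopf} gives Theorem \ref{thm:puls}.

For each integer $n\ge1$, let $L_n\ge n$ be a threshold in Proposition \ref{prop:trunc} for $T_0=n^2$. Given a small $\nu$, let $n$ be the largest integer with $nL_n\le1/\nu$. Put $L=1/(n\nu)$, and let $U^\nu(t,x)$ be the state $V(t/\nu,x/\nu)$. As $\nu\to0$,
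\[
n\to\infty,\qquad L\to\infty,\qquad \nu L=1/n\to0,\qquad T_\nu:=\nu T_0L=n\to\infty .
\]
The squared $L^2$ distance from $U^\nu(0,\cdot)$ to the Riemann data is $O(\nu L)$. Statements (i) and (ii) of Theorem \ref{thm:main} now follow from \eqref{VL} and Propositions \ref{prop:hopf} and \ref{prop:trunc}. In the middle sector, the weak limit of $(v^\nu,u^\nu,E^\nu)$ is $(\av{v_\infty},u_L,\av{e_\infty}+\frac12u_L^2)$.

In the coordinates $(t,\xi)$, the periodic solution satisfies
\[
\partial_t(v,u,E)+\partial_\xi(-u-v,\ P-u,\ Pu-E)=0.
\]
The time average of the flux is therefore independent of $\xi$. Comparing $\xi\to\pm\infty$ gives
\begin{equation}\label{avRH}
u_L=1-\av{v_\infty},\qquad p_L=\delta+u_L,\qquad \av{e_\infty}=e_r+\delta u_L+\tfrac12u_L^2.
\end{equation}
So the mean state lies on the curve \eqref{prof}, and
\begin{equation}\label{jensen}
K(\av{v_\infty})=p_L\av{v_\infty}-\theta(\av{e_\infty})=\av{\theta(e_\infty)}-\theta(\av{e_\infty}).
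\end{equation}

Suppose that $e''(\theta_l)\ne0$. For small $r$, the function $\theta$ is strictly convex or strictly concave on the range of $e_\infty$. Then \eqref{jensen} is not zero, so the pressure of the limit state, $\theta(\av{e_\infty})/\av{v_\infty}$, differs from $p_L=\delta+u_L$. The limit violates the jump condition for the momentum on the line $x=t$. This proves (iii).

If $\theta(e)$ is affine, then \eqref{jensen} vanishes. Since $v_l$ is an isolated zero of $K$, we get $\av{v_\infty}=v_l$ for small $r$. Hence $U_L=U_l$ and the weak limit is the shock. The entropy is a strictly concave function of $(v,e)$, so $\av{s_\infty}<s_l$. This proves (iv).

Corollary \ref{cor} follows from Theorem \ref{thm:puls} and the same computation. For its last assertion, note that an Euler shock of speed one with left velocity $u_L$ would have the left state \eqref{avRH}, and this would force $K(\av{v_\infty})=0$. It remains to prove the three propositions.

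\section{Proof of Proposition \ref{prop:spec}}

System \eqref{fuchs} depends on $z$ and $k$ only through $zk$. Thus $\cE(in;k,e_0)=\cE_h(ink;e_0)$, where $\cE_h$ is the Evans function for $\mu=\mu_h$.

\subsection{The limit of a concentrated viscosity}
Let $v_0\in(v_l,1)$ correspond to $e_0$. In \eqref{ell}-\eqref{E0} and in Subsection \ref{sub:roots}, the quantities $\Delta,P,K,\alpha$ are evaluated at $v_0$. Put $d=v_0-v_l$, $c=c_l$, $\Gamma=\theta_e(e_l)/v_l$ and
\begin{equation}\label{ell}
\ell_P=c-\Gamma d,\qquad \ell_u=c(c-1),\qquad \ell_v=\frac{p_l}{v_l}=c^2-\Gamma p_l,\qquad \ell_\omega=d(c^2+c-\Gamma d).
\end{equation}
With $\zeta=z/(PK)$, define
\begin{equation}\label{entry}
\hat v_0=-\frac{\Delta^2}P,\qquad \hat u_0=-\frac{\delta\Delta}P,\qquad \hat P_0=\hat u_0-\Delta,
\end{equation}
\begin{equation}\label{exit}
\begin{gathered}
\hat v_1=\hat v_0e^{-\zeta},\qquad \hat u_1=\hat u_0,\qquad \hat P_1=\hat P_0+\hat u_0\zeta,\\
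\omega_1=\alpha\Delta-\alpha\hat u_0\zeta+\Big(1-\alpha\Delta+\frac{\Delta^2}K\zeta\Big)e^{-\zeta},
\end{gathered}
\end{equation}
and
\begin{equation}\label{E0}
\cE_0=\ell_\omega\omega_1-\ell_P\hat P_1-\ell_u\hat u_1-\ell_v\hat v_1,\qquad \cW_0=p_l\hat v_1+d\hat P_1-d^2\omega_1.
\end{equation}

\begin{lemma}\label{lem:limit}
With suitable normalizations, $\cE_h\to\cE_0$ in $C^1$ as $h\to0$, on compact sets of $(z,e_0)\in(i\R\setminus\{0\})\times(e_r,e_l)$. On the same sets there are functions $\cW_h\to\cW_0$ such that, at a zero of $\cE_h$, the value $\cW_h$ is a nonzero multiple of the wake amplitude.
\end{lemma}

\begin{proof}
Away from $e_0$, the function $\mu_h$ is analytic in $h$ at $h=0$ and vanishes there. So the limiting system is \eqref{red} without the terms in $d\xi$. In the variables
\[
I_1=\hat u+\hat v,\qquad I_2=\hat P+\hat v,\qquad I_3=P\hat v,
\]
it reads
\begin{equation}\label{zero}
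\dot\omega=0,\qquad \dot I_1=\omega,\qquad \dot I_2=2\omega,\qquad \dot I_3=-I_2.
\end{equation}

\noindent$\bullet$ \textbf{The right end.} For small $h$, system \eqref{fuchs} has one exponent near $1$ and three near $0$. The first is the one that defines $Y^+$. Hence $Y^+$ is analytic at $h=0$, where it is the solution of \eqref{zero} with $Y(1)=0$. We normalize it by $\omega=1$. Then $(I_1,I_2,I_3)=-(\Delta,2\Delta,\Delta^2)$, which gives \eqref{entry} at $v_0$.

\smallskip
\noindent$\bullet$ \textbf{The peak.} Write $e=e_0+y$ with $y$ real and $|y|\le y_0$. In the unknowns $(\omega,\hat v,\hat u,\hat P)$, the matrix of \eqref{red} with respect to $e$ has the form $N_0(e)+z\mu_hN_1(e)$, with $N_0$ and $N_1$ analytic. The integral of $|\mu_h|$ over $\sqrt h\le|y|\le y_0$ tends to zero. On $|y|\le\sqrt h$, the integral of $\mu_h$ tends to one, that of $|N_0|$ tends to zero, and $N_1=N_1(e_0)+o(1)$. By Gronwall's inequality, the transfer matrix converges to that of \eqref{zero} with the factor $\exp(zN_1(e_0))$ inserted at $e_0$.

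Since $d\xi=-\mu\,de/(PK)$, this factor is the flow of \eqref{red} with $v=v_0$ frozen, as $X=-z\xi$ runs from $0$ to $\zeta$:
\[
\omega_X=-\Big(\omega+\alpha\hat P+\frac PK\hat v\Big),\qquad \hat v_X=-\hat v,\qquad \hat u_X=0,\qquad \hat P_X=\hat u.
\]
Solving with the data \eqref{entry} and $\omega=1$ gives \eqref{exit}.

\smallskip
\noindent$\bullet$ \textbf{The left end.} Let $\tilde c$ be the root near $c$ of $(\tilde c^2-c^2)(\tilde c-1)=zm\tilde c$, where $m=\mu_h(e_l)/v_l=O(h)$. A direct substitution in \eqref{const} shows that
\begin{equation}\label{left}
(\tilde c-1)\psi+Q-\frac\varpi{\tilde c}=(\tilde c-1)I_1+I_2-\frac{\Gamma I_3}{\tilde c}-\frac{z\mu_h\hat v+K\omega}{v_l(\tilde c-1)}
\end{equation}
is a left eigenvector, with
\[
\kappa=-\frac z{\tilde c-1}=-\frac z{c-1}+\frac{z^2m}{2(c-1)^3}+O(m^2).
\]
For imaginary $z\neq0$ and small $h$, this is the root with $\re\kappa<0$. Likewise $I_3=\eps+p\phi$ is a left eigenvector with $\kappa=z$.

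As functionals of $Y$, both eigenvectors are analytic at $h=0$. Their adjoint exponents are $O(h)$, and all adjoint exponents are near $0$ or $-1$. So they generate adjoint Frobenius solutions $Y^-$ and $Y^0$ which are analytic at $h=0$. We normalize $Y^-$ by multiplying \eqref{left} by $-c$, and put $\cW_h=Y^0Y^+$. If $Y^+$ is bounded, letting $\xi\to-\infty$ in \eqref{wake} shows that $\cW_h$ is a nonzero multiple of $\mathcal A$.

For $h=0$, we evaluate both pairings at $v_l$, where $K\omega=0$. They equal $\Gamma I_3-cI_2-c(c-1)I_1$ and $I_3$. By \eqref{zero}, passing from $v_0$ to $v_l$ replaces $(I_1,I_2,I_3)$ by
\[
(I_1-d\omega_1,\ I_2-2d\omega_1,\ I_3+dI_2-d^2\omega_1).
\]
Since $P+d=p_l$, we obtain \eqref{E0}.

All three limits are uniform for $(z,e_0)$ in a complex neighborhood of a given point, and the functions involved are holomorphic there. The convergence therefore holds in $C^1$.
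\end{proof}

\subsection{Imaginary roots of the limit}\label{sub:roots}

\begin{lemma}\label{lem:E0}
For small $\delta$, there are $\Delta\in(\sqrt\delta,2\sqrt\delta)$ and $y>0$ such that $\cE_0=0$ and $\cW_0\ne0$ at $\zeta=iy$. This is the only zero of $\cE_0$ on the positive imaginary axis, and the differential of $\cE_0$ with respect to $(y,\Delta)$ is invertible there.
\end{lemma}

\begin{proof}
By \eqref{exit} and \eqref{E0}, $\cE_0=A_0+A_1\zeta+(B_0+B_1\zeta)e^{-\zeta}$, where
\begin{align*}
A_0&=\ell_\omega\alpha\Delta-\ell_P\hat P_0-\ell_u\hat u_0,&A_1&=\frac{\delta\Delta}P(\ell_P+\alpha\ell_\omega),\\
B_0&=\ell_\omega(1-\alpha\Delta)-\ell_v\hat v_0,&B_1&=\frac{\Delta^2}K\ell_\omega.
\end{align*}
These coefficients are real and analytic in $\Delta$. Let $\sqrt\delta\le\Delta\le2\sqrt\delta$ and $\delta\to0$. By Lemma \ref{lem:shock}, $d$ is bounded below, $P/\Delta\to1$, $K/\Delta\to1$ and $\alpha\Delta\to2$. Moreover $\hat v_0,\hat u_0,\hat P_0\to0$.

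Since $d<p_l$, we have $\ell_\omega\ge d(c+\ell_v)$. Also $\Gamma d\le\Lambda_0\ell_v$ and $c^2\le(1+\Lambda_0)\ell_v$. Hence $|\ell_P|+\ell_u+\ell_v\lesssim\ell_\omega$, uniformly in $\delta$. It follows that
\[
\frac{A_0}{\ell_\omega}=2+o(1),\qquad \frac{B_0}{\ell_\omega}=-1+o(1),\qquad \frac{A_1}{\ell_\omega}=(2+o(1))\frac\delta\Delta,\qquad \frac{B_1}{\ell_\omega}=(1+o(1))\Delta .
\]
Now fix $\delta$ small. Then $A_0>|B_0|$ and $A_1,B_1>0$ on the whole interval, while $B_1-A_1$ is negative at $\sqrt\delta$ and positive at $2\sqrt\delta$. Let $\Delta_*$ be its largest zero in this interval, and let $\Delta>\Delta_*$.

Put $A=A_0+iA_1y$ and $B=B_0+iB_1y$. For $y>0$, the equality $|A|=|B|$ holds only for
\[
y=y(\Delta):=\Big(\frac{A_0^2-B_0^2}{B_1^2-A_1^2}\Big)^{1/2}.
\]
At this value, $\cE_0(iy)=0$ if and only if
\[
\Xi(\Delta):=y+\arg A-\arg B\in\pi+2\pi\mathbb Z .
\]
By analyticity, $y(\Delta)=(\Delta-\Delta_*)^{-n/2}g(\Delta)$ with an integer $n\ge1$ and an analytic $g>0$. So $y\to\infty$ and $dy/d\Delta\to-\infty$ as $\Delta\downarrow\Delta_*$. The derivatives of $\arg A$ and $\arg B$ along the curve are $O(y^{-2}|dy/d\Delta|+y^{-1})$. Thus $\Xi\to\infty$, and $d\Xi/d\Delta\neq0$ near $\Delta_*$. We obtain zeros of $\cE_0$ with arbitrarily large $y$.

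These zeros are nondegenerate. Indeed, near each of them the equation is $\log(-Be^{-iy}/A)=0$. The real part has the $y$-derivative $(B_1^2-A_1^2)y/|A|^2\ne0$. Along the zero curve of the real part, the imaginary part has the derivative $-d\Xi/d\Delta\ne0$.

Finally, at a zero we can eliminate $\omega_1$ from \eqref{E0}. Since $\hat u_1$ and $\hat v_1$ stay bounded as $y\to\infty$,
\[
\cW_0=\Big(d-\frac{d^2\ell_P}{\ell_\omega}\Big)\hat P_1+O(1)=\frac{d^2c^2}{\ell_\omega}\,i\hat u_0y+O(1).
\]
This is not zero for large $y$.
\end{proof}

\subsection{Conclusion}
The map $(k,e_0)\mapsto(y,\Delta)$, with $y=k/(PK)$, is a local diffeomorphism. By Lemmas \ref{lem:limit} and \ref{lem:E0}, for $0<h<h_0$ the function $\cE_h(ik;e_0)$ has a unique zero $(k(h),e_0(h))$ near the zero of $\cE_0$. This zero is nondegenerate, converges as $h\to0$, and has a nonzero wake amplitude. So (a) and (c) hold. By the analytic implicit function theorem, the zero depends analytically on $h\in(0,h_0)$.

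Fix $n\ge2$. The set of $h\in(0,h_0)$ with $\cE_h(ink(h);e_0(h))=0$ is locally the zero set of a real-analytic function. Hence it is either discrete or the whole interval. As $h\to0$, this function tends to the value of $\cE_0$ at $\zeta=iny$, which is not zero. So the set is discrete. The union of these sets over $n$ is countable, and (b) holds for every $h$ outside it. \qed

\section{Proof of Proposition \ref{prop:hopf}}

\subsection{Function spaces}
We work on the cylinder $(t,\xi)\in(\R/2\pi\mathbb Z)\times\R$. The time derivative at fixed $x$ is $D=\partial_t-\partial_\xi$. Choose $a>0$ so small that $4a$ is less than each of the following quantities at $\lambda_*$: the decay rates of the profile; the numbers $|\re\kappa|$ in Lemma \ref{lem:roots} for $z\in i\mathbb Z\setminus\{0\}$, at both end states; and the infimum of $(p+\theta_eP)/\mu$ along the profile.

Let $\cY$ be the space of real functions $f$ with $\cosh(a\xi)f\in H^6$. For $f\in\cY$, put
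\[
\mathcal If(t,\xi)=\int_0^\infty f(t-\tau,\xi+\tau)\,d\tau,\qquad f_\infty(x)=\int_\R f(x-\xi,\xi)\,d\xi .
\]
Then $D\mathcal If=f$. The function $\mathcal If$ is bounded in the uniformly local space $H^6_{\rm ul}$ and is $O(e^{-a\xi})$ as $\xi\to+\infty$. As $\xi\to-\infty$, we have $\mathcal If-f_\infty(\xi+t)=O(e^{a\xi})$. The last two bounds hold with four derivatives.

Let $\cX$ be the Banach space, with the graph norm, of all $\bw=(\psi,Q,\varpi,\eps)$ such that
\[
(\psi,Q,\varpi)\in\cY^3+\{(b_1,b_2,b_2)\chi(\xi):b_1,b_2\in\R\},\qquad \eps\in\mathcal I\cY,\qquad D\psi+Q_\xi,\ \psi_\xi,\ D\varpi\in\cY.
\]
Let $\mathcal F(\bw,\lambda)$ be the four left sides of \eqref{sysP}, evaluated at the sum of $\bw$ and the profile for the parameter $\lambda$. Every nonlinear term is a smooth function of $(P,p,e,\lambda)$ multiplied by $P-p$, and $P-p\in\cY$. The space $H^6_{\rm ul}$ is an algebra and acts boundedly on $\cY$ by multiplication. Hence $\mathcal F$ is a smooth map from a neighborhood of $(0,\lambda_*)$ in $\cX\times\R^2$ to $\cY^4$, and $\mathcal F(0,\lambda)=0$.

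Put $\cL(\lambda)=\partial_\bw\mathcal F(0,\lambda)$ and $\cL=\cL(\lambda_*)$. The equation $\cL\bw=f$ reads
\begin{equation}\label{L}
\begin{aligned}
&D\psi+Q_\xi=f_1,&&\psi_\xi+g_1(Q-\varpi)+q_2=f_2,\\
&D\varpi-g_2(Q-\varpi)+q_3=f_3,\qquad&&D\eps-Pg_1(Q-\varpi)+q_4=f_4.
\end{aligned}
\end{equation}
Here $g_1=v/\mu$ and $g_2=(p+\theta_eP)/\mu$ are positive. The terms $q_i$ are linear in $(Q,\varpi,\eps)$, and $q_2$ does not contain $Q$. Their coefficients contain the factor $P-p$, so they are $O(e^{-2a|\xi|})$ together with all derivatives.

On the Fourier mode $e^{int}$, the operator $\cL$ acts as
\[
\cL_n=S\big(\partial_\xi-M_n(\xi)\big):\cX_n\to\cY_n^4,
\]
with a constant invertible matrix $S$. The equation $\cL_n\bw=0$ is equivalent to \eqref{lin} with $z=in$. Write $\|f\|=\|\cosh(a\xi)f\|_{L^2(\R)}$. The norm of $\cY_n$ is $\sum_{j\le6}(1+|n|)^{6-j}\|\partial_\xi^jf\|$.

\subsection{The linearized operator}

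\begin{lemma}\label{lem:high}
For large $|n|$, we have $\|\bw\|_{\cX_n}\le C\|\cL_n\bw\|_{\cY_n^4}$, with $C$ independent of $n$.
\end{lemma}

\begin{proof}
Let $f=\cL_n\bw$. Regard the last two equations in \eqref{L} as a system for $e^{-in\xi}(\varpi,\eps)$. Its matrix is independent of $n$, and is an integrable perturbation of $\left(\begin{smallmatrix}g_2&0\\Pg_1&0\end{smallmatrix}\right)$. Its propagator is therefore bounded in the direction of decreasing $\xi$. Integrating from $+\infty$ bounds $\sup|(\varpi,\eps)|$. Since $g_2\ge4a$, the third equation then bounds $\|\varpi\|$. Thus
\begin{equation}\label{transp}
\sup_\xi|(\varpi,\eps)|+\|\varpi\|\lesssim\|Q\|+\|f\|.
\end{equation}
Apply $D=in-\partial_\xi$ to the second equation, and use the other three to eliminate $D\psi$, $D\varpi$ and $D\eps$. This gives
\[
g_1(inQ-Q')-Q''=inf_2-(f_1+f_2)'+q,\qquad \|q\|\lesssim\|Q\|+\|f\|.
\]
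Multiply by $\cosh^2(a\xi)\overline Q$, integrate, and take real and imaginary parts. We obtain
\[
|n|\|Q\|^2+\|Q'\|^2\lesssim|n|\|f\|\|Q\|+(\|Q\|+\|f\|)(\|Q\|+\|Q'\|).
\]
For large $|n|$, it follows that $\|Q\|\lesssim\|f\|$. The second equation now bounds $\|\psi'\|$. Since $\psi$ decays at both ends, $\|\psi\|\lesssim\|\psi'\|$. Therefore
\[
\|(\psi,Q,\varpi)\|+\sup|\eps|\lesssim\|f\| .
\]
The derivative $\bw'$ solves \eqref{L} with $f$ replaced by $f'+O(|Q|+|\varpi|+e^{-2a|\xi|}|\eps|)$. By induction, the same quantity for $\partial_\xi^j\bw$ is bounded by $C\sum_{i\le j}\|\partial_\xi^if\|$ for $j\le6$. The remaining parts of the graph norm are read off from \eqref{L}.
\end{proof}

Let $\by^\pm(\xi;\lambda)$ be the solutions $Y^\pm$ for $z=i$, written in the variables $(\psi,Q,\varpi,\eps)$. Put $\bw_*=\re(e^{it}\by^+)$ at $\lambda=\lambda_*$. For $f\in\cY^4$, let $f^{(1)}$ be its coefficient of $e^{it}$, and define at $\lambda_*$
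\[
\mathcal Jf=\int_\R\by^-S^{-1}f^{(1)}\,d\xi\in\mathbb C .
\]

\begin{lemma}\label{lem:fred}
The kernel of $\cL$ has dimension three and contains $\bw_*$. The range of $\cL$ is $\ker\mathcal J$. Moreover,
\begin{equation}\label{mel}
\mathcal J\big(\partial_\lambda\cL(\lambda_*)\bw_*\big)=\tfrac12\,\partial_\lambda\cE(i;\lambda_*).
\end{equation}
\end{lemma}

\begin{proof}
We use Palmer's theorem \cite{Pal}. Suppose that $M(\xi)$ has limits $M(\pm\infty)$ with no eigenvalue on the lines $\re\kappa=\mp a$. Then $\partial_\xi-M$ is Fredholm between the Sobolev spaces with weight $\cosh(a\xi)$, with index $n_++n_--4$. Here $n_+$ counts the eigenvalues of $M(+\infty)$ with $\re\kappa<-a$, and $n_-$ counts those of $M(-\infty)$ with $\re\kappa>a$.

For $n\ne0$, Lemma \ref{lem:roots} gives $n_+=1$ and $n_-=2$. The space $\cX_n$ is the weighted space $H^7$ enlarged by the single function $\chi e^{in\xi}(0,0,0,1)$. So $\cL_n$ has index zero. By \eqref{wake}, its kernel is nontrivial exactly when $\cE(in)=0$. Proposition \ref{prop:spec} and complex conjugation show that $\cL_n$ is invertible for $|n|\ge2$. By Lemma \ref{lem:high}, the inverses are uniformly bounded.

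For $n=1$, the kernel is spanned by $\by^+$. The row $\by^-$ is bounded and decays at $-\infty$. Integration by parts shows that $\by^-S^{-1}$ annihilates the range of $\cL_1$, so it spans the cokernel.

For $n=0$, the exponents of \eqref{const} are $0,0,0$ and $(c^2-1)/m$. Hence $n_+=n_-=1$. The space $\cX_0$ contains three additional constants at $-\infty$, so $\cL_0$ has index one. Its kernel is spanned by the derivative of the profile, because $n_+=1$. Thus $\cL_0$ is onto. This proves the first two assertions.

Let $\partial$ denote a derivative in $\lambda$ at $\lambda_*$. The equations for $\by^\pm$ give
\[
(\by^-\partial\by^+)'=\by^-(\partial M_{1})\by^+=-\big((\partial\by^-)\by^+\big)',
\]
where $M_1$ is the matrix of the mode $n=1$. The product $\by^-\partial\by^+$ vanishes at $+\infty$, and $(\partial\by^-)\by^+$ vanishes at $-\infty$. Integrating over the two half-lines gives $\partial\cE=-\int_\R\by^-(\partial M_1)\by^+d\xi$, which is \eqref{mel}.
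\end{proof}

\subsection{Conclusion}
Let $\widetilde\cX$ be a closed complement of $\ker\cL$ in $\cX$. Since $\mathcal F(0,\lambda)=0$, the map
\[
(r,\tilde\bw,\lambda)\mapsto r^{-1}\mathcal F\big(r(\bw_*+\tilde\bw),\lambda\big),\qquad \tilde\bw\in\widetilde\cX,
\]
extends smoothly to $r=0$ and vanishes at $(0,0,\lambda_*)$. Its differential in $(\tilde\bw,\lambda)$ there is
\[
(\tilde\bw,\tilde\lambda)\mapsto\cL\tilde\bw+\big(\tilde\lambda\cdot\partial_\lambda\cL(\lambda_*)\big)\bw_* .
\]
By Lemma \ref{lem:fred} and Proposition \ref{prop:spec}(a), this is an isomorphism onto $\cY^4$. The implicit function theorem gives solutions $\bw=r\bw_*+O(r^2)$ in $\cX$, with $\lambda=\lambda_*+O(r)$.

The regularity and the decay follow from the definition of $\cX$ and the embedding $H^6\subset C^4$. The end states of the profile do not depend on $\lambda$. Therefore \eqref{wake} gives \eqref{einf}. \qed

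\section{Proof of Proposition \ref{prop:trunc}}

We return to the coordinates $(t,x)$, with $t\ge0$. Put $V^\infty=V^\sharp$, $w=\sech(a\xi)$ and $H=H^1(\R;\R^3)$. All constants are independent of $L\in[1,\infty]$.

\subsection{Linear estimates}
The linearization of \eqref{syss} at $V^L$, for $Z=(\psi,\varpi,\varsigma)$, has the form
\begin{equation}\label{linL}
\psi_t+\varpi_x-(m\psi_x)_x=(R_1)_x,\qquad \varpi_t+c^2\psi_x=R_2,\qquad \varsigma_t=R_3 .
\end{equation}
Here $R_1$ is linear in $(\varpi,\varsigma)$, and $R_2,R_3$ are linear in $(\varpi,\varsigma,\psi_x)$. Their coefficients contain the factor $u^\sharp_x$. Hence these coefficients and their $x$-derivatives are $O(w)$. The functions $m$ and $c^2$ are bounded above and below and have bounded $x$-derivatives. Since the modification in \eqref{VL} is independent of $t$, we also have $(c^2)_t=O(w)$. System \eqref{linL} couples a parabolic equation with two ordinary differential equations in $t$, and is well posed in $H$.

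\begin{lemma}\label{lem:energy}
For every $\eta\in(0,1)$ and $t\ge t_0$, solutions of \eqref{linL} satisfy
\[
\|Z(t)\|_H^2+\int_{t_0}^t\|\psi_x\|_{H^1}^2dt'\le C_\eta\Big(e^{\eta(t-t_0)}\|Z(t_0)\|_H^2+\int_{t_0}^te^{\eta(t-t')}\!\int_\R w\psi^2\,dx\,dt'\Big).
\]
\end{lemma}

\begin{proof}
Let $\varrho=\exp\big(M\int_{-\infty}^\xi w\big)$, so that $\varrho_x=-\varrho_t=Mw\varrho$. Put $\mathsf E[Z]=\int\varrho(\psi^2+c^{-2}\varpi^2+\varsigma^2)\,dx$. Integration by parts and Young's inequality give
\begin{align*}
\frac d{dt}\mathsf E[Z]&+\int\varrho m\psi_x^2+M\int w\varrho(c^{-2}\varpi^2+\varsigma^2)\\
&\le C\int w\varrho(\varpi^2+\varsigma^2)+CM\int w\varrho|\psi|(|\varpi|+|\varsigma|+|\psi_x|),
\end{align*}
with $C$ independent of $M$. Fix $M$ large. Another use of Young's inequality gives, for some $c_1>0$,
\begin{equation}\label{en0}
\frac d{dt}\mathsf E[Z]+c_1\int\big(\psi_x^2+w(\varpi^2+\varsigma^2)\big)\le C\int w\psi^2 .
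\end{equation}
The derivative $Z_x$ solves \eqref{linL} with terms of size $O(|\psi_x|+w|\varpi|+w|\varsigma|)$ added to the $R_i$. The same computation yields
\[
\frac d{dt}\mathsf E[Z_x]+c_1\int\psi_{xx}^2\le\eta\,\mathsf E[Z_x]+C_\eta\int\big(\psi_x^2+w(\varpi^2+\varsigma^2)\big).
\]
Add a small multiple of this inequality, depending on $\eta$, to \eqref{en0}, and apply Gronwall's inequality.
\end{proof}

On a time interval $[t_0,t_0+\tau]$, let $\|Z\|_\tau=\|Z\|_{L^\infty H}+\|\psi_x\|_{L^2H^1}$. If forcing terms $F_i$ are added to the $R_i$, the same proof gives
\begin{equation}\label{forced}
\|Z\|_\tau\le C_\tau\big(\|Z(t_0)\|_H+\|F_1\|_{L^2H^1}+\|(F_2,F_3)\|_{L^1H^1}\big).
\end{equation}

\begin{lemma}\label{lem:local}
Let $Z^L$ and $Z^\infty$ solve \eqref{linL} for $L$ and for $L=\infty$, with the same value $Z_0$ at time $t_0\ge0$. Then, for $t_0\le t\le t_0+\tau$,
\[
\int_\R w|Z^L-Z^\infty|^2dx\le C_\tau e^{-aL}\|Z_0\|_H^2 .
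\]
\end{lemma}

\begin{proof}
The difference solves the system for $L=\infty$, with zero data and forcing terms $F_i=O(|Z^L|+|\psi^L_x|)$. These terms are supported in $x\le-L$, where $w\le2e^{-aL}$. Perform the $L^2$ energy estimate with the weight $w$ in place of $\varrho$. Since $|w_t|+|w_x|\le2aw$, Gronwall's inequality and \eqref{forced} give the result.
\end{proof}

\subsection{The period map}
Let $\Phi:H\to H$ send $Z(0,\cdot)$ to $Z(2\pi,\cdot+2\pi)$, where $Z$ solves \eqref{linL} with $L=\infty$. Given $\tau\in2\pi\mathbb N$, let $\Psi^L_j$ send $Z(j\tau,\cdot+j\tau)$ to $Z((j+1)\tau,\cdot+(j+1)\tau)$, where $Z$ solves \eqref{linL} for the parameter $L$. By periodicity, $\Psi_j^\infty=\Psi:=\Phi^{\tau/2\pi}$ for all $j$.

\begin{lemma}\label{lem:split}
For every $\beta_0\in(0,1)$ there are $\beta\in(0,\beta_0)$, $\tau\in2\pi\mathbb N$, and a projection $\cQ$ of finite rank commuting with $\Psi$, with the following properties. Put $\Lambda=e^{\beta\tau}$, $H_u=\cQ H$ and $H_s=\ker\cQ$. Then $\Psi$ is invertible on $H_u$ and, for all large $L$ and all $j\ge0$,
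\begin{equation}\label{split}
\|(\Psi|_{H_u})^{-1}\|\le\frac1{2\Lambda},\qquad \|(1-\cQ)\Psi^L_j|_{H_s}\|\le\frac\Lambda4,\qquad \|(1-\cQ)\Psi^L_j\|\le C_\tau .
\end{equation}
Moreover, $\sup_j\|\cQ(\Psi^L_j-\Psi)\|\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Take $L=\infty$. The map $\mathcal K_n:Z(0)\mapsto w^{1/2}\psi\in L^2((0,2\pi n)\times\R)$ is compact. Indeed, $\psi$ is bounded in $L^2H^2\cap H^1L^2$ and $w$ decays. So $\|\mathcal K_nZ\|\le\|Z\|_H$ on a closed subspace of finite codimension. By Lemma \ref{lem:energy}, $\Phi^n$ is within distance $(2C_\eta)^{1/2}e^{\pi n\eta}$ of an operator of finite rank. Since $\eta$ is arbitrary, the essential spectral radius of $\Phi$ is at most one. Outside the closed unit disk, the spectrum thus consists of isolated eigenvalues of finite multiplicity.

Choose $\beta\in(0,\beta_0)$ such that the circle of radius $e^{2\pi\beta}$ misses the spectrum. Let $\cQ$ be the spectral projection for its exterior; it is a real operator. There are $0<\beta'<\beta<\beta''$ such that $\|(\Phi|_{H_u})^{-n}\|\le Ce^{-2\pi n\beta''}$, and such that solutions starting in $H_s$ satisfy $\|Z^\infty(t)\|_H\le Ce^{\beta't}\|Z^\infty(0)\|_H$.

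Let $Z\in H_s$. Apply Lemma \ref{lem:energy} with $\eta=\beta'$ on $[j\tau,(j+1)\tau]$, and use Lemma \ref{lem:local} to replace $\psi^L$ by $\psi^\infty$ in the last integral. This gives
\[
\|\Psi^L_jZ\|_H\le\big(Ce^{\beta'\tau}+C_\tau e^{-aL/2}\big)\|Z\|_H,
\]
with $C$ independent of $\tau$. Taking first $\tau$ and then $L$ large proves the first two bounds in \eqref{split}. The third follows from \eqref{forced}.

The operator $\cQ$ is given by finitely many inner products in $H$. Approximate the vectors defining them by functions in $C_c^\infty$. The last assertion then follows from Lemma \ref{lem:local} and the uniform boundedness of $\Psi^L_j$.
\end{proof}

\subsection{Conclusion}
Given $T_0$, apply Lemma \ref{lem:split} with $\beta_0\le a/(8T_0)$. The constants below may depend on $T_0$.

Write $V=V^L+Z$. Then \eqref{syss} becomes \eqref{linL} with two kinds of forcing terms. The first is the residual of $V^L$. It is supported in $x\le-L$ and contains the factor $u^\sharp_x$, so its norm on the right side of \eqref{forced} is $O(e^{-aL})$. The second is the Taylor remainder, of size
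\[
F_1=O(|Z||\psi_x|+w|Z|^2),\qquad F_2,F_3=O(|Z||\psi_x|+\psi_x^2+w|Z|^2).
\]
Since $H^1$ is an algebra, the remainder is a smooth map, vanishing to second order at $Z=0$, from the norm $\|\cdot\|_\tau$ to the norms on the right side of \eqref{forced}.

By the contraction mapping theorem, for large $L$ and small data $Z$ at time $j\tau$, there is a strong solution on $[j\tau,(j+1)\tau]$. Its norm $\|\cdot\|_\tau$ is $O(\|Z\|_H+e^{-aL})$. In the moving frame, it defines a continuous map
\begin{equation}\label{Nj}
\mathcal N_j(Z)=\Psi^L_jZ+O(\|Z\|_H^2+e^{-aL}),
\end{equation}
and the bounds are uniform in $j$.

Put $J=\lfloor aL/(4\beta\tau)\rfloor$ and $\rr_j=e^{-aL/2}\Lambda^j$. For large $L$ we have $J\tau\ge T_0L$, and $e^{-aL/2}\le\rr_j\le e^{-aL/4}$ for $0\le j\le J$. So for $\|Z\|_H\le2\rr_j$, the error in \eqref{Nj} is $o(\rr_j)$, uniformly in $j$ as $L\to\infty$. Fix $b\in(0,1)$ with $C_\tau b\le\Lambda/4$, where $C_\tau$ is the constant in \eqref{split}. Consider the finite-dimensional compact convex set
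\[
\mathcal C=\big\{(Z^u_0,\dots,Z^u_J)\in H_u^{J+1}:\ \|Z^u_j\|_H\le b\rr_j\big\}.
\]
For a point of $\mathcal C$, define recursively
\[
Z^s_0=0,\qquad Z_j=Z^u_j+Z^s_j,\qquad Z^s_{j+1}=(1-\cQ)\mathcal N_j(Z_j).
\]
If $\|Z^s_j\|_H\le\rr_j$, then \eqref{split} gives
\[
\|Z^s_{j+1}\|_H\le\big(\tfrac14\Lambda+C_\tau b+o(1)\big)\rr_j\le\rr_{j+1}.
\]
So this bound holds for all $j\le J$. Now put $\widetilde Z^u_J=0$ and, for $j<J$,
\[
\widetilde Z^u_j=(\Psi|_{H_u})^{-1}\Big[Z^u_{j+1}-\big(\cQ\mathcal N_j(Z_j)-\Psi Z^u_j\big)\Big].
\]
We have $\cQ\Psi Z_j=\Psi Z^u_j$. By \eqref{Nj} and the last assertion of Lemma \ref{lem:split}, the term in parentheses is $o(\rr_j)$. Hence
\[
\|\widetilde Z^u_j\|_H\le\frac{b\Lambda+o(1)}{2\Lambda}\,\rr_j\le b\rr_j .
\]
Thus $(Z^u_j)\mapsto(\widetilde Z^u_j)$ is a continuous map of $\mathcal C$ into itself. By Brouwer's theorem, it has a fixed point. At this point $Z^u_{j+1}=\cQ\mathcal N_j(Z_j)$, so that $Z_{j+1}=\mathcal N_j(Z_j)$ for all $j<J$.

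The solution of \eqref{syss} with initial value $V^L(0,\cdot)+Z_0$ therefore exists on $[0,J\tau]$. It satisfies $\|V-V^L\|_H\le Ce^{-aL/4}\le e^{-aL/5}$ for large $L$. This proves Proposition \ref{prop:trunc}, and completes the proof of the main results. \qed

\end{document}
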